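\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fM}{\mathfrak M}
\newcommand{\MG}{\mathcal M_G^{\delta}(C)}
\newcommand{\SU}{\mathcal{SU}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
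\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Recognition of moduli spaces of bundles]{Recognition of moduli spaces of principal bundles\\ over a curve by their minimal rational tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D20, 14H60, 14J45, 53C10}
\keywords{principal bundle, Hecke curve, minimal rational tangents, contact manifold}

\begin{document}

\begin{abstract}
The variety of minimal rational tangents of a moduli space of principal bundles over a curve is a bundle of adjoint varieties over that curve. We prove a converse. Suppose that the variety of minimal rational tangents of a Fano variety $X$ of Picard number one is smoothly fibred over a curve of positive genus, and that the fibration does not degenerate along the minimal rational curves through a general point. Then the fibres are the adjoint varieties of a simple Lie algebra $\fg$, and up to finite covers \'etale in codimension one, $X$ is a moduli space of $\Aut(\fg)$-bundles over the curve. We also show that the moduli spaces of vector, symplectic, orthogonal and exceptional bundles in large genus are recognized by their minimal rational tangents at general points, together with the nonvanishing of one local invariant.
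\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a compact Riemann surface of genus $g\ge 2$ and $G$ a simply connected simple complex group. Denote by $\MG$ the moduli space of semistable $G$-bundles over $C$ twisted by a central element $\delta$. These Fano varieties of Picard number one include the spaces $\SU_C(r,L)$ of vector bundles with fixed determinant, and the moduli spaces of symplectic and spin bundles.

The Hecke curves through a general point of $\MG$ form a bundle over $C$ whose fibre is the adjoint variety of $G$. Their tangent directions make up the variety of minimal rational tangents, or VMRT. It was studied for vector bundles by Hwang and Ramanan \cite{H00,H02,HR04}, and for symplectic and orthogonal bundles by Choe, Chung and Lee \cite{CCL22} and by Choe, Hitching and Hong \cite{CHH22}, who deduced the simplicity of the tangent bundle. Hecke curves have since been used to prove the stability of the tangent sheaf \cite{WW26} and, for rank two and odd degree, the K-stability of the moduli space \cite{CR26}.

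Our aim is to go in the opposite direction and to recover the moduli space from its VMRT. Recognition theorems of this kind are known for many rational homogeneous spaces and some almost homogeneous ones; see \cite{M08,HH08,HL21}. There the VMRT has the same projective type at all general points, so that it defines a $G$-structure or a Cartan geometry. On $\MG$ its projective type has as many moduli as $\MG$ itself, and we know of no earlier recognition theorem for these spaces. Let $X$ be a normal $\mathbb Q$-factorial projective variety of Picard number one whose VMRT is smoothly fibred over a curve of positive genus. Call the fibration \emph{persistent} if it stays smooth along every minimal rational curve through a general point. We prove the following.
\begin{itemize}
\item The fibres of a persistent fibration are the adjoint varieties of a simple Lie algebra $\fg$ (\S 3).
\item If the fibration is persistent, then the base curve $C$ is independent of the point, and $X$ is a moduli space of $\Aut(\fg)$-bundles over $C$, up to finite covers \'etale in codimension one (\S 4, Theorem \ref{main}).
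\item Suppose instead that the VMRT at each general point of $X$ is that of a general $G$-bundle over a curve of large genus. If a local invariant, the \emph{twist}, is not identically zero, then $X$ is a finite quotient of $\MG$. The twist is nonzero whenever the family of minimal rational curves is smooth and proper over $X$ in codimension one (\S 5, Theorem \ref{recog}).
\end{itemize}
The hypothesis of Theorem \ref{main} mentions no group, no bundle and no stability condition. Every $\MG$ of large genus satisfies it. For example, a Fano manifold of Picard number one whose VMRT is a persistently fibred surface must be $\SU_C(2,L)$ with $\deg L$ odd.

The idea of building a group out of smooth families of rational curves comes from work on the Campana--Peternell conjecture \cite{M02,OSWW17}. Here it leads to an affine Grassmannian in place of a flag manifold. The passage from local to global follows Hwang and Mok \cite{HM01}.

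One limitation should be pointed out. Both theorems assume something beyond the projective type of the VMRT at general points. For varieties of larger Picard number this is unavoidable, since the twist can vanish. We do not know whether it can vanish on a Fano manifold of Picard number one whose VMRT is that of a general $G$-bundle; see Remark \ref{last}.

\section{Preliminary results}

Here we fix our conventions and recall what we need about rational curves, contact manifolds and Hecke curves. We work over $\CC$.

\begin{notation}
Throughout, $X$ is a normal $\mathbb Q$-factorial projective variety of dimension $n$ and Picard number one. An open subset is \emph{big} if its complement has codimension at least two. A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale over a big open subset. Projective spaces parameterize lines.
\end{notation}

\subsection{Minimal rational curves}\label{mrc}
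We refer to \cite{K96,H01} for this subsection. Let $\cK$ be an irreducible component of the normalized space of rational curves on $X$, with universal $\PP^1$-bundle $\rho\colon\cU\to\cK$ and evaluation map $\ev\colon\cU\to X$. We make the following standing assumption.
\begin{quote}
For general $x\in X$, the fibre $\cU_x=\ev^{-1}(x)$ is a connected projective manifold of dimension $m\ge1$, the curves it parameterizes lie in the smooth locus of $X$, and the tangent map $\tau_x\colon \cU_x\to\PP(T_xX)$ is an embedding.
\end{quote}
The image $\cC_x$ of $\tau_x$ is the VMRT at $x$, and we identify it with $\cU_x$. The assumption implies that $-K_X$ is ample.

We regard a member $R$ of $\cK$ as a fibre of $\rho$ and put $f=\ev|_R$. Since $\tau_x$ is an immersion, each member through a general point is \emph{standard}:
\[
f^*T_X\cong\cO(2)\oplus\cO(1)^m\oplus\cO^{n-1-m}.
\]
Along a standard member, $\ev$ is smooth, and $T_R\cK=H^0(R,N)$ for the normal bundle $N$. Write $N^+=U\otimes\cO(1)$ for the positive part of $N$. Put $\cT=T_{\cU/X}$ and $\cL=T_{\cU/\cK}^*$, so that $\cL$ restricts to $\cO(1)$ on $\cC_x$. For $u\in R$, the space $\cT_u$ consists of the sections of $N$ vanishing at $u$. Hence
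\begin{equation}\label{vertical}
\cT|_R=U\otimes\cO(-1)\ \subset\ H^0(R,N^+)\otimes\cO,\qquad \cL|_R=\cO(-2).
\end{equation}
When $x=f(u)$ is general, the affine tangent space to $\cC_x$ at $u$ is the fibre of the positive part of $f^*T_X$. Its annihilator is therefore the vector space
\[
W=H^0(R,f^*\Omega_X),
\]
which does not depend on $u$.

A general member meets every prime divisor of $X$, since the Picard number is one. It avoids any given subset of codimension two in $X$ or in $\cU$. We will also use the following well-known fact; compare \cite[\S2]{H01}.

\begin{lemma}\label{connected}
A rational map on $X$ which is constant on general members of $\cK$ is constant. A foliation tangent to the general members is all of $T_X$.
\end{lemma}

\begin{proof}
A general member avoids the indeterminacy locus of the map. If the map were nonconstant, that member would miss the preimage of a fixed general hypersurface, which is impossible. Next, the loci swept out by chains of general members from a general point are the general fibres of a rational map contracting those members. So these loci are dense. They are also tangent to any foliation as in the statement.
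\end{proof}

\subsection{Adjoint varieties}
Let $\fg$ be a simple Lie algebra with highest root $\alpha$. Its \emph{adjoint variety} $A\subset\PP(\fg)$ is the orbit of the highest root line. The coroot $\alpha^\vee$ defines a grading $\fg=\fg_{-2}\oplus\dots\oplus\fg_2$ with $\dim\fg_{\pm2}=1$. The tangent space to $A$ at $[\fg_2]$ is $\fg_{-1}\oplus\fg_{-2}$, and $\fg_{-1}$ defines an invariant contact structure.

Recall that a \emph{contact form} on a manifold $F$ of dimension $2k+1$ is a section $\theta$ of $\Omega_F\otimes L$, for a line bundle $L$, such that $\theta\wedge(d\theta)^k$ has no zeros. Then $K_F^{-1}\cong L^{k+1}$. The sheaf of contact vector fields is isomorphic to $L$, so $H^0(F,L)$ is a Lie algebra. We use two standard results.

\begin{proposition}\label{contactfacts}
\textup{(1)} \textup{(\cite{B61}, \cite[\S1]{B98})} A projective contact manifold with $L$ very ample is the adjoint variety of the simple Lie algebra $\fg=H^0(F,L)$. Its group of contact automorphisms is $\Aut(\fg)$.

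\textup{(2)} \textup{(\cite[\S2]{L95})} A smooth proper family of contact manifolds is locally trivial near any fibre with $H^1(F,L)=0$.
\end{proposition}

\subsection{Hecke curves}\label{hecke}
Let $\fM$ be a connected component of the stack of $\Aut(\fg)$-bundles over a curve $C$ of genus $g\ge2$. Let $M$ be its moduli space of semistable bundles, and $M^{rs}$ the smooth open subset of stable bundles without automorphisms. If $(\fg,g)\ne(\mathfrak{sl}_2,2)$, then $M$ is a normal projective variety, $M^{rs}$ is big both in $M$ and in $\fM$, and $-K_M$ is ample, being the determinant bundle of the adjoint representation. See \cite{R96,F93,BLS98}, and \cite{ORT} for disconnected groups.

We call $M$ \emph{inner} if its bundles reduce to the identity component of $\Aut(\fg)$. In that case $M$ has a quasi-\'etale cover $\MG$, whose smooth locus is simply connected \cite{BMP21}. Orthogonal bundles of even rank with nontrivial determinant give examples which are not inner.

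For $E\in\fM$, let $\cA_E\subset\PP(\ad E)$ be the associated bundle of adjoint varieties. Take $[e]\in\cA_E$ over $p\in C$ and a coordinate $z$ centered at $p$. Regluing $E$ at $p$ by $\exp(te/z)$ gives a family which extends over $t\in\PP^1$ as a line in the affine Grassmannian. This is the \emph{Hecke curve} of $(E,p,[e])$; see \cite{NR78,CCL22,WW26}. Its tangent vector at $E$ is the class $[e/z]\in H^1(C,\ad E)$ of the principal part $e/z$. By Serre duality these classes span $H^1(C,\ad E)$, and the tangent map
\begin{equation}\label{hecketangent}
\cA_E\dashrightarrow\PP H^1(C,\ad E)
\end{equation}
is given by the complete linear system $H^0(C,\ad E\otimes K_C)$.

The Hecke curves are the fibres of a $\PP^1$-fibration of the stack of triples $(E,p,[e])$, which is smooth over $\fM$. So a general Hecke curve is a free curve in $M^{rs}$. Its anticanonical degree is $\dim\cA_E+2$. If \eqref{hecketangent} is an embedding for general $E$, it follows that a general Hecke curve is standard and that all its small deformations are Hecke curves.

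We say that a bundle over $\PP^1$ has \emph{type} $\lambda$ if it is induced from $\cO(1)$ by the cocharacter $\lambda$.

\begin{lemma}\label{heckecriterion}
Let $\cE$ be an $\Aut(\fg)$-bundle over $\PP^1\times C$ which is trivial on $\PP^1\times\{q\}$ for all $q\ne p$. Suppose that it has type $\alpha^\vee$ on $\PP^1\times\{p\}$, with nonzero Kodaira--Spencer class in the direction of $C$. Then $u\mapsto\cE_u$ is the Hecke curve of $(\cE_u,p,[e(u)])$, where $e(u)$ spans the subbundle $\cO(2)$ of $\ad\cE|_{\PP^1\times\{p\}}$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a small disc around $p$. Over $\PP^1\times\Delta$, the bundle of a Hecke curve is induced, through the subgroup $\mathrm{SL}_2$ of the root $\alpha$, from the extension of $\cO(1)$ by $\cO(-1)$ with class $z$. For a bundle of type $\alpha^\vee$, the deformation space is $H^1(\PP^1,\cO(-2))=\CC$. So this family and $\cE|_{\PP^1\times\Delta}$ are both miniversal, and they are isomorphic for a suitable coordinate $z$. Over $C\setminus\{p\}$ the bundle $\cE$ is canonically constant in the direction of $\PP^1$, and any isomorphism respects this structure over the punctured disc. Thus $\cE$ is obtained by the regluing above.
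\end{proof}

\subsection{Extension of local equivalences}
We need a form of the Cartan--Fubini theorem of \cite{HM01} which allows singularities. The proof follows the one given there.

\begin{proposition}\label{extension}
Assume $(\fg,g)\ne(\mathfrak{sl}_2,2)$. Let $V$ be an irreducible variety with \'etale maps to $X$ and to $M^{rs}$, under which germs of general members of $\cK$ correspond to germs of general Hecke curves. Then there is a normal projective variety with quasi-\'etale maps to both $X$ and $M$.

If $M$ is inner, then $X\cong\MG/\Lambda$ for a finite group $\Lambda$ acting freely in codimension one. If moreover $X$ is smooth, then $\Lambda$ is trivial.
\end{proposition}

\begin{proof}
A general point of $V$ gives a local biholomorphism $\varphi$ from $X$ to $M$. It matches a general member $R$ through that point with a standard Hecke curve $R'$. It induces a biholomorphism $\psi$ between neighborhoods of $[R]$ and $[R']$ in the two parameter spaces. By \eqref{vertical}, the map $u\mapsto\cT_u$ embeds $R$ in the Grassmannian $\mathrm{Gr}(m,T_R\cK)$, and likewise for $R'$ and for all nearby curves. The differential of $\psi$ carries an arc of each embedded curve to an arc of the corresponding one, and so it identifies the whole curves. We obtain an isomorphism of the universal families over the two neighborhoods which preserves $\cT$. Since the evaluation maps are submersions, $\varphi$ continues along all of $R$ as a local biholomorphism.

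Let $Z_X$ and $Z_M$ be the normalizations of $X$ and $M$ in the function field of the image of $V$ in $X\times M$. By the preceding paragraph, the finite map $Z_X\to X$ and the birational map $Z_X\dashrightarrow Z_M$ are local isomorphisms at every point lying over a general member of $\cK$. Each prime divisor of $Z_X$ contains such a point.

The same holds with the roles of $X$ and $M$ exchanged, once we know that a general Hecke curve meets any prime divisor $B\subset M$. If it did not, the preimage of $B$ in the stack of triples would be a union of Hecke curves. The tangent space to $B$ at a general point would then contain all the classes $[e/z]$, which is impossible since they span.

Thus $Z_X$ and $Z_M$ are quasi-\'etale over $X$ and $M$, and they are isomorphic in codimension one. Both have ample anticanonical class, so they are isomorphic.

If $M$ is inner, then $\MG$ dominates $Z_M$. The resulting quasi-\'etale map $\MG\to X$ is Galois, because the smooth locus of $\MG$ is simply connected. Finally, a Fano manifold is simply connected, so by purity it has no nontrivial quasi-\'etale cover.
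\end{proof}

\section{Homogeneity of the fibres}

In this section we attach a twisted one-form to a fibration of the VMRT, and we show that it is a contact form when the fibration is persistent.

\begin{defn}
A \emph{fibration of the VMRT} consists of a dense open subset $X^\circ$ of the smooth locus of $X$ and a factorization
\[
\cU^\circ=\ev^{-1}(X^\circ)\ \xrightarrow{\ \pi\ }\ Y\ \xrightarrow{\ h\ }\ X^\circ
\]
of $\ev$ into smooth projective morphisms with connected fibres, where the fibres $C_x$ of $h$ are curves of genus $g\ge1$. It is \emph{persistent} if $X^\circ$ contains every member of $\cK$ through a general point of $X$.
\end{defn}

Put $\cH=\cL\otimes\pi^*T_h$. Let $R$ be a standard member and $u\in R\cap\cU^\circ$. By \eqref{vertical}, a vector $v\in T_{\pi,u}\subset\cT_u$ can be written as $a\otimes s(u)$, with $a\in U$ and $s$ a local frame of $\cO(-1)$. The section $d\pi(a\otimes s)$ of $\pi^*T_h|_R$ vanishes at $u$, so it has a well-defined derivative $\theta(v)\in\cH_u$. This defines a homomorphism
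\[
\theta\colon T_\pi\longrightarrow\cH
\]
on the standard locus of $\cU^\circ$, which we call the \emph{twist}. Equivalently, the hyperplanes $T_{\pi,u}\subset\cT_u$ define a rational map, and hence a morphism,
\[
\gamma_R\colon R\longrightarrow\PP(U^*),
\]
and $\theta|_R$ is the differential of $\gamma_R$.

\begin{lemma}\label{alongR}
Let $R$ be a standard member contained in $X^\circ$. Then $Y\times_XR\cong R\times C$ for a curve $C$, and $\pi$ maps $R$ to a constant section $R\times\{p\}$. Moreover,
\[
T_\pi|_R\cong\cO(-1)^{m-2}\oplus\cO(-2),
\]
and $\theta|_R$ is a surjection onto $\cH|_R\cong\cO(-2)$ with kernel $\cO(-1)^{m-2}$.
\end{lemma}

\begin{proof}
A smooth family of curves of positive genus over $\PP^1$ with a section is trivial, and its sections are constant. So $d\pi$ restricts to a surjection $U\otimes\cO(-1)\to\cO$. This is given by a surjective linear map $U\to H^0(\cO(1))$, say with kernel $U_0$. It follows that $T_\pi|_R\cong(U_0\otimes\cO(-1))\oplus\cO(-2)$, and that $\gamma_R$ is an isomorphism onto the line $\PP(U_0^\perp)$. Hence $\theta|_R$ has no zeros and kills $U_0\otimes\cO(-1)$.
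\end{proof}

The next proof uses a partial connection as in Bott's vanishing theorem \cite{B70}. It is also related to the computation of the Atiyah class of a contact line bundle in \cite{KPSW00}.

\begin{proposition}\label{contact}
Let $F$ be a connected projective manifold, $L$ an ample line bundle and $\theta\in H^0(F,\Omega_F\otimes L)$ a section without zeros. Then $\theta$ is a contact form.
\end{proposition}

\begin{proof}
Put $l=\dim F$. Let $\widehat F$ be the complement of the zero section in $L^{-1}$, with Euler field $\mathsf e$. Then $\theta$ is a one-form on $\widehat F$ which is homogeneous of degree one and kills $\mathsf e$. The two-form $\omega=d\theta$ satisfies $\omega(\mathsf e,\cdot)=\theta$. We must show that $\omega$ has rank $l+1$ everywhere.

Choose a $C^\infty$ vector field $\xi$ on $\widehat F$ of type $(1,0)$, homogeneous of degree $-1$, with $\theta(\xi)=1$. The form $\eta=\omega(\cdot,\xi)$ is $\CC^*$-invariant and has $\eta(\mathsf e)=1$. It is thus a connection form, and $\bar\partial\eta$ descends to a Dolbeault representative of a nonzero multiple of $c_1(L)$.

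Since $\omega$ is holomorphic, $\bar\partial\eta=\pm\omega(\cdot,\bar\partial\xi)$. So the $(1,0)$-components of $\bar\partial\eta$ lie in the subspace of the image of $\omega$ which kills $\mathsf e$. This subspace has dimension $\rk\omega-1$. Therefore
\[
(\bar\partial\eta)^j=0\quad\text{at every point where }\rk\omega\le j.
\]
As $L^l>0$, the form $\omega$ is nondegenerate somewhere. Its degeneracy locus is then the divisor $D\subset F$ of its Pfaffian. Along $D$ we have $\rk\omega\le l-1$, because the rank is even. Hence $L^{l-1}\cdot D=0$, and $D$ is empty.
\end{proof}

\begin{proposition}\label{bundle}
Suppose that the fibration is persistent. Then $g\ge2$, and there are a simple Lie algebra $\fg$ and an $\Aut(\fg)$-bundle $\cE$ over $Y$ such that $\pi\colon\cU^\circ\to Y$ is the associated bundle of adjoint varieties. Its relative contact form is $\theta$, and $\pi_*\cL\cong\ad\cE\otimes K_h$.
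\end{proposition}

\begin{proof}
For general $x$, the twist has no zeros on $\cC_x$ by Lemma \ref{alongR}. By Propositions \ref{contact} and \ref{contactfacts}(1), we have $m=2k+2$, and the fibres of $\cC_x\to C_x$ are adjoint varieties with contact form $\theta$. We now extend this to all fibres of $\pi$.

The fibres of $\cU^\circ\to X^\circ$ are irreducible. So a prime divisor of $\cU^\circ$ which misses the general fibre is the full preimage of a divisor of $X^\circ$, and it meets a general member $R$. In particular, the nonstandard locus has codimension at least two in $\cU^\circ$, and $\theta$ extends over it. Now $\theta\wedge(d\theta)^k$ is a section of $K_\pi\otimes\cH^{k+1}$ without zeros on the general fibre $\cC_x$. By Lemma \ref{alongR}, this line bundle has degree $m-2(k+1)=0$ on $R$. Hence the section has no zeros at all, and every fibre $F$ of $\pi$ is a contact manifold with contact line bundle $\cL|_F$.

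We claim that $\cL|_F$ is nef. A complete curve $T\to F$ gives a ruled surface with a section of self-intersection $-\cL\cdot T$. The evaluation map contracts this section but not the rulings, so the self-intersection is at most zero by the Hodge index theorem. Also $\cL|_F$ is big, as its top intersection number does not depend on $F$. Since $\cL|_F\cong K_F\otimes\cL^{k+2}$, the Kawamata--Viehweg theorem gives $H^i(F,\cL)=0$ for $i>0$. By Proposition \ref{contactfacts}(2), the family $\pi$ of contact manifolds is locally trivial. We take for $\cE$ the frame bundle of the bundle of Lie algebras $\pi_*\cH$.

Finally, each $\pi_*\cH^j$ has degree zero on $C_x$, being associated to $\cE$. So $\cH^m=0$ on $\cC_x$, and
\[
0<\deg\cC_x=m(2g-2)\deg A.\qedhere
\]
\end{proof}

\section{Reconstruction of the moduli space}

We keep the notation of Proposition \ref{bundle} and assume that the fibration is persistent. By Lemmas \ref{alongR} and \ref{connected}, all the curves $C_x$ are isomorphic to one curve $C$. Since $g\ge2$, the family $h$ becomes a product over a finite \'etale cover of $X^\circ$. So $\cE$ is a family of bundles over $C$. We will show that its classifying map is generically \'etale.

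\subsection{Minimal rational curves as Hecke curves}

\begin{proposition}\label{ishecke}
Let $R$ be a general member of $\cK$, lying over $p\in C$. Then $\cE|_{R\times C}$ is a Hecke curve. At each $u\in R$ it is the Hecke curve of the point $u\in\cU_{f(u)}=\cA_{\cE_u}$.
\end{proposition}

\begin{proof}
We check the three hypotheses of Lemma \ref{heckecriterion}. Let $\sigma$ be the tautological section of $\cU\times_XR\to R$. It lies over $R\times\{p\}$, and its normal bundle is $\cT|_R$.

First, $\sigma$ reduces $\cE|_{R\times\{p\}}$ to the parabolic subgroup with Lie algebra $\fg_0\oplus\fg_1\oplus\fg_2$. By Lemma \ref{alongR}, the bundles associated to $\fg_{-1}$ and $\fg_{-2}$ are $\cO(-1)^{m-2}$ and $\cO(-2)$. The Levi subgroup acts faithfully on $\fg_{-1}\oplus\fg_{-2}$, so by Grothendieck's theorem the induced Levi bundle has type $\alpha^\vee$. The bundles associated to $\fg_1$ and $\fg_2$ are positive and have no $H^1$. Hence $\cE|_{R\times\{p\}}$ has type $\alpha^\vee$, and $\sigma$ is given by the subbundle $\cO(2)$.

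Second, suppose that the Kodaira--Spencer class at $p$ vanishes. Then $\sigma$ extends over the first infinitesimal neighborhood of $p$. This splits the sequence
\[
0\to T_\pi|_R\to\cT|_R\to\cO\to0,
\]
contrary to $\cT|_R\cong\cO(-1)^m$.

Third, suppose that $\cE|_{R\times\{q\}}$ has dominant type $\lambda\ne0$ for some $q\ne p$. Its topological type is independent of $q$, so $\lambda$ lies in the coroot lattice. In particular $\lambda$ is not minuscule, and $\langle\lambda,\alpha\rangle\ge2$. The highest root line gives a section $\sigma'$ over $R\times\{q\}$ on which $\cL^{-1}$ has degree at least two. The tangent maps give a nonzero homomorphism $\cL^{-1}|_{\sigma'}\to f^*T_X$. Since $R$ is standard, its image lies in $T_R$. So for general $u$, the distinct points $\sigma(u)$ and $\sigma'(u)$ have the same image under the embedding $\tau_{f(u)}$. This is a contradiction.
\end{proof}

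\subsection{Kodaira--Spencer map}
The homomorphism $\ev^*\Omega_X\to\cL$ induces a map $\Omega_{X^\circ}\to h_*(\ad\cE\otimes K_h)$. Let $\iota$ be its Serre dual, and let $\kappa$ be the Kodaira--Spencer map of $\cE$:
\[
R^1h_*\ad\cE\ \xrightarrow{\ \iota\ }\ T_{X^\circ}\ \xrightarrow{\ \kappa\ }\ R^1h_*\ad\cE .
\]
By construction, $\iota[e/z]$ spans the line $\tau_x([e])$ for general $x$.

\begin{proposition}\label{KS}
At a general point $x$, the map $\kappa\colon T_xX\to H^1(C,\ad\cE_x)$ is an isomorphism.
\end{proposition}

\begin{proof}
By Proposition \ref{ishecke}, the class $[e/z]$ is an eigenvector of $\kappa\iota$ with nonzero eigenvalue for general $[e]\in\cC_x$. These classes form an irreducible cone which spans $H^1(C,\ad\cE_x)$. Hence $\kappa\iota=c(x)\,\mathrm{id}$ with $c(x)\ne0$.

The endomorphism $\Phi=\iota\kappa$ of $T_{X^\circ}$ satisfies $\Phi^2=c\Phi$. Here $c=\operatorname{tr}\Phi/\rk\Phi$ is regular on the big open set $X^\circ$, so it is constant. Thus $T_{X^\circ}=\cD\oplus\cD'$, where $\cD=\operatorname{im}\Phi$ is generically the span of the VMRT.

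On a general member $R$, the bundle $\cD|_R$ is nef and contains the positive part of $f^*T_X$. So $\cD'|_R$ is trivial, and the Lie bracket $T_R\otimes\cD|_R\to\cD'|_R$ vanishes for degree reasons. The lines $T_R$ span $\cD$, so $\cD$ is integrable. By Lemma \ref{connected} we have $\cD=T_X$. Hence $\iota$ is surjective, and both $\iota$ and $\kappa$ are isomorphisms at $x$.
\end{proof}

\subsection{Classification}
We can now prove our first main result.

\begin{theorem}\label{main}
Let $X$ be a normal $\mathbb Q$-factorial projective variety of Picard number one with a family $\cK$ of minimal rational curves as in \S\ref{mrc}. Suppose that its VMRT has a persistent fibration over curves of positive genus.

Then these curves are isomorphic to a fixed curve $C$ of genus at least two, and the fibres are the adjoint varieties of a simple Lie algebra $\fg$. There is a component $M$ of the moduli space of semistable $\Aut(\fg)$-bundles over $C$ such that $X$ and $M$ have a common quasi-\'etale cover, on which general members of $\cK$ correspond to Hecke curves. If $M$ is inner, then $X$ is the quotient of some $\MG$ by a finite group acting freely in codimension one.
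\end{theorem}

\begin{proof}
The first two assertions were proved above. By Proposition \ref{KS}, the classifying map of $\cE$ is smooth on a dense open subset $V$ of a connected \'etale cover of $X^\circ$. So $\cE_x$ is a general bundle in some component $\fM$, and $n=(g-1)\dim\fg$. The case $(\fg,g)=(\mathfrak{sl}_2,2)$ does not occur, since a ruled surface does not embed in $\PP^2$. After shrinking $V$ we get an \'etale map $V\to M^{rs}$. It matches members of $\cK$ with Hecke curves by Proposition \ref{ishecke}. Now apply Proposition \ref{extension}.
\end{proof}

\begin{corollary}
Let $X$ be a Fano manifold of Picard number one whose VMRT is a smooth surface with a persistent fibration. Then $X\cong\SU_C(2,L)$ for a curve $C$ and a line bundle $L$ of odd degree.
\end{corollary}

\begin{proof}
Here $\fg=\mathfrak{sl}_2$, which has no outer automorphisms, and $g\ge3$. So $X\cong\SU_C(2,L)$. This variety is singular when $\deg L$ is even \cite{NR69}.
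\end{proof}

\begin{remark}
Conversely, $\MG$ satisfies the hypotheses of Theorem \ref{main} for large $g$. Its tangent map is an embedding by Lemma \ref{good} below; see \cite{HR04,CHH22} for better genus bounds for the classical groups. The complement of $M^{rs}$ in $\fM$ has codimension at least $g-1$. Passing from a locus to the union of the Hecke curves meeting it lowers the codimension by at most $m+1$. So for $g>2m+3$, no chain of two Hecke curves from a general point leaves $M^{rs}$. This gives persistence.
\end{remark}

\section{Rigidity of the Hecke tangents}

In this section we drop the assumption of persistence, and prescribe instead the projective type of the VMRT at general points. Fix $G$, $\delta$ and $g$, and put $d=\dim\fg$.

\begin{defn}
A stable bundle $E\in\MG$ is \emph{good} if
\begin{enumerate}
\item[(i)] $h^0(C,\ad E(D))=0$ for all effective divisors $D$ of degree three, and
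\item[(ii)] $h^0(C,\End(\ad E)(2p))=1$ for general $p\in C$.
\end{enumerate}
\end{defn}

By (i) we have $g\ge4$, and $H^0(C,\ad E\otimes K_C)$ surjects onto $(\ad E\otimes K_C)|_D$ for every such $D$. In particular \eqref{hecketangent} is an embedding.

\begin{theorem}\label{recog}
Let $X$ and $\cK$ be as in \S\ref{mrc}. Suppose that for general $x$, the VMRT $\cC_x$ is projectively equivalent to $\cA_{E_x}\subset\PP H^1(C_x,\ad E_x)$ for a good bundle $E_x$ over a curve $C_x$, both of which may depend on $x$. Let $\theta$ be the twist of the Albanese fibration $\cC_x\to C_x$.
\begin{enumerate}
\item If $\ev$ is smooth and proper over a big open subset of $X$, then $\theta$ is not identically zero.
\item If $\theta$ is not identically zero, then the curves $C_x$ are isomorphic to a fixed curve $C$, and $X\cong\MG/\Lambda$ for a finite group $\Lambda$ acting freely in codimension one. If $X$ is smooth, then $X\cong\MG$.
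\end{enumerate}
\end{theorem}

The rest of the section contains the proof. We begin by checking that good bundles exist.

\begin{lemma}\label{good}
A general $E\in\MG$ is good if $g\ge2d+2$. For $G=\mathrm{SL}_r$ it suffices that $g\ge7$.
\end{lemma}

\begin{proof}
Wang and Wen \cite[Theorem 1.3]{WW26} show that, for a representation of the adjoint group without invariants, the associated bundle twisted by $(g-1)p$ has no sections when $(E,p)$ is general. Applied to $\End_0\fg$, this gives (ii). For $\mathrm{SL}_r$, condition (i) is \cite[Proposition 3.2]{HR04}.

In general, suppose that the triples $(E,D,s)$ with $0\ne s\in H^0(\ad E(D))$ dominate the moduli space. At a general triple, the first-order deformations of $E$ to which $s$ extends with $D$ fixed have codimension at most three. By duality, the map
\[
[s,\cdot]\colon H^0(\ad E\otimes K_C(-D))\to H^0(\ad E\otimes K_C)
\]
has rank at most three. Its source has dimension at least $d(g-4)$. Its kernel lies in $H^0(\mathfrak z\otimes K_C)$, where the centralizer $\mathfrak z$ of $s$ is a subbundle of rank at most $d-2$ in the semistable bundle $\ad E$. Clifford's theorem bounds the dimension of this space by $(d-2)g$. Hence $2g\le4d+3$.
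\end{proof}

From now on we assume the hypothesis of Theorem \ref{recog}. The Albanese maps form a fibration of the VMRT over some dense open set $X^\circ$. On the smooth locus of $\ev$, let $\cN\subset\cT^*$ be the saturated subsheaf which extends $\pi^*K_h$. It is a line subbundle outside codimension two, and so along a general member $R$. Thus
\begin{equation}\label{degN}
\cN|_R\cong\cO(1-\deg\gamma_R)\ \subset\ U^*\otimes\cO(1).
\end{equation}

Put $S=\cU\times_XR$, and let $\sigma$ be the tautological section of $S\to R$. Each $w\in W$ defines a section $s_w$ of $\cL$ on $S$ which vanishes to second order along $\sigma$. By \eqref{vertical}, the leading term of a section of $\cL$ vanishing to order $j$ along $\sigma$ is a section of
\begin{equation}\label{graded}
\Sym^jU^*\otimes\cO(j-2).
\end{equation}
So the quadratic terms give a linear map $W\to\Sym^2U^*$. Its image $\II$ is the second fundamental form of the VMRT, which is constant along $R$.

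Let $u\in R$ be general. It is a point of $\cC_{f(u)}\cong\cA_E$ lying over some point $p$ of the base curve $C_u$. Put $\cQ_u=\pi_*\cL\cong\ad E\otimes K_{C_u}$. Let $\cW_u\subset\cQ_u$ be the subsheaf of those sections which, as sections of $\cL$, vanish to second order at $u$. Then
\begin{equation}\label{lattices}
\cQ_u(-2p)\subset\cW_u\subset\cQ_u,\qquad H^0(C_u,\cW_u)=W.
\end{equation}

\begin{lemma}\label{sheafW}
\textup{(1)} Taking quadratic terms identifies the fibre of $\cW_u$ at $p$ with $\II$. The image of $\cW_u\cap\cQ_u(-p)$ in this fibre is $\gamma_R(u)\cdot U^*$.

\textup{(2)} The bundle $\cW_u$ is generated by $W$, and the resulting map from $C_u$ to the Grassmannian of $d$-dimensional quotients of $W$ is birational onto its image.
\end{lemma}

\begin{proof}
For $[e]\in A$ we have $\fg=\CC e+[\fg,e]+[\fg,[\fg,e]]$. So no nonzero section of $\cO_A(1)$ vanishes to third order at a point. Choose a frame $s_0,\dots,s_{d-1}$ of $\cQ_u$ near $p$ adapted to the order of vanishing at $u$ along the fibre of $\pi$. Thus $s_0(u)\ne0$, the sections $s_1,\dots,s_{m-1}$ give coordinates on the fibre, and the remaining ones have independent quadratic terms on it. After subtracting multiples of $zs_0$, we may assume that the remaining ones lie in $\cW_u$. Then
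\[
z^2s_0,\quad zs_1,\dots,zs_{m-1},\quad s_m,\dots,s_{d-1}
\]
is a frame of $\cW_u$ with independent quadratic terms. The quadratic terms of the first $m$ span $\gamma_R(u)\cdot U^*$. Condition (i) for $D=3p$ shows that $W$ generates $\cW_u$ at $p$. This proves (1).

Condition (i) for $D=2p+q$ gives generation at $q\ne p$. Now let $p,q,q'$ be distinct. Then $H^0(\cQ_u(-p))$ surjects onto the sum of the fibres at $q$ and $q'$, and $W$ meets $H^0(\cQ_u(-p))$ in a hyperplane. So the image of $W$ in this sum has dimension at least $2d-1>d$. Hence $q$ and $q'$ define different quotients of $W$.
\end{proof}

The next proposition is the key step. It says that if the twist is nonzero, then the whole bundle $\cW_u$, and not only its fibre $\II$, is constant along $R$.

\begin{proposition}\label{constant}
Suppose that $\theta\not\equiv0$. Then $\deg\gamma_R=1$ for general $R$, and the pointed curve $(C_u,p)$, together with the quotient $W\otimes\cO\to\cW_u$, is independent of the general point $u\in R$.
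\end{proposition}

\begin{proof}
Choose $w_1,\dots,w_d\in W$ whose quadratic terms $q_1,\dots,q_d$ form a basis of $\II$. By Lemma \ref{sheafW}, they form a frame of $\cW_u$ near $p$ for general $u$.

Since $\dim W=d(g-1)-m-1>d$, some nonzero $w\in W$ has no quadratic term. Then $s_w$ vanishes along $\sigma$ to a finite order $j+2$ with $j\ge1$. Expanding $s_w$ in the frame, we see that its leading term lies in the subbundle $\cN^j\cdot\II\cong(\cN^j|_R)^{\oplus d}$ of \eqref{graded}. So $\cN|_R$ has nonnegative degree. As $\gamma_R$ is nonconstant, \eqref{degN} gives $\deg\gamma_R=1$ and $\cN|_R\cong\cO$.

Near $\sigma$, the kernel of $\cN$ is a regular foliation on $S$ which extends the fibration $\pi$. Consider the sheaf on $R$ of formal functions along $\sigma$ which are constant on its leaves. It is filtered by order of vanishing, with graded pieces $\cN^j|_R\cong\cO$. Since $H^1(R,\cO)=0$, it has a global section $z$ which vanishes on $\sigma$ and whose differential generates $\cN|_R$. For general $u$, this section restricts to a formal coordinate on $C_u$ at $p$.

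For any $w\in W$ and general $u$, we can now write
\[
s_w=\sum_{j\ge0}\ \sum_{i=1}^d a_{ij}(u)\,z^js_{w_i}.
\]
We claim that all the coefficients $a_{ij}$ are constant. Suppose that this is known for $j<l$, and subtract those terms from $s_w$. The result is a formal section of $\cL$ along all of $\sigma$, vanishing to order $l+2$. Its term of that order is $\sum_ia_{il}(u)(dz)^lq_i$. The sections $(dz)^lq_i$ are independent at every point of $R$. So each $a_{il}$ extends to a regular function on $R$, and is constant. This proves the claim by induction.

It follows that the formal arc at $p$ of the map in Lemma \ref{sheafW}(2) does not depend on $u$. The curve $C_u$ is the normalization of the Zariski closure of this arc, the point $p$ is determined by the arc, and $\cW_u$ is the pullback of the universal quotient bundle.
\end{proof}

Suppose that $\theta\not\equiv0$. By Proposition \ref{constant} and Lemma \ref{connected}, the curves $C_x$ are isomorphic to a fixed curve $C$. The projective equivalences in the hypothesis are parameterized by a scheme of finite type which dominates $X$. Taking a multisection, we find an irreducible variety $V$ \'etale over $X$, a family $\cE$ of good bundles over $V\times C$, and identifications
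\[
T_xV=H^1(C,\ad\cE_x)
\]
which are algebraic in $x$ and carry $\cC_x$ to $\cA_{\cE_x}$. The Kodaira--Spencer map of $\cE$ becomes an endomorphism $\kappa$ of $T_xV$.

\begin{proposition}\label{scalar}
For general $x$, the endomorphism $\kappa$ is a nonzero scalar.
\end{proposition}

\begin{proof}
Put $E=\cE_x$. Let $P_1(p)\subset P_2(p)\subset H^1(C,\ad E)$ be the spaces of classes of principal parts at $p$ of order at most one and two. By (i) they form subbundles of the trivial bundle over $C$, with
\[
P_1\cong\ad E\otimes T_C,\qquad P_2/P_1\cong\ad E\otimes T_C^2.
\]

Let $R$ be a general member through $x$, lying over $p$, with tangent vector $v\in P_1(p)$ at $x$. Since $\Aut(C)$ is discrete, the trivialization of the curves $C_u$ in Proposition \ref{constant} agrees locally with the given one. So $\cW_u$ is a fixed bundle $\cW$ over $C$, and by \eqref{lattices},
\[
\cW\subset\cQ_u\subset\cW(2p)\subset\cQ_u(2p).
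\]
Differentiating the sections of $\cQ_u$ with respect to $u$ inside $\cW(2p)$ gives a principal part $\eta$ at $p$, of order at most two, with values in $\End\cQ_u=\End(\ad E)$. Up to sign, its class in $H^1(C,\End(\ad E))$ is the Kodaira--Spencer class of the family $\cQ_u$. This class is the image of $\kappa(v)$ under the adjoint representation.

By Lemma \ref{sheafW}(1), the subsheaf $\cQ_u\subset\cW(2p)$ determines the subspace $\gamma_R(u)\cdot U^*$ of $\II$, and hence the point $\gamma_R(u)$. As $\gamma_R$ is an embedding, $\eta\ne0$. By (ii), the class of $\eta$ is nonzero, and so $\kappa(v)\ne0$. Applying a $G$-equivariant retraction $\End\fg\to\fg$ to $\eta$, we also see that $\kappa(v)\in P_2(p)$.

The vectors $v$ span $P_1(p)$, so $\kappa(P_1)\subset P_2$. Condition (ii) implies that $\ad E$ is simple, and therefore $H^0(C,\End(\ad E)\otimes T_C)=0$. Hence the induced map $P_1\to P_2/P_1$ is zero. So $\kappa$ restricts to an endomorphism of the simple bundle $P_1$, which is a scalar. The spaces $P_1(p)$ span $H^1(C,\ad E)$, and the result follows.
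\end{proof}

\begin{proof}[Proof of Theorem \ref{recog}]
(1) Work over the given big open subset. Evaluating the holomorphic one-forms on the fibres of $\ev$ gives a map $\ev^*\ev_*\cT^*\to\cN$. It is surjective on the general fibre of $\ev$. It is not identically zero on any fibre, and all fibres are irreducible. So it is surjective outside codimension two, and hence along a general member $R$.

The family $S\to R$ is smooth and projective over $\PP^1$, so its Albanese variety is a constant abelian variety $J$. Normalize the Albanese map to send $\sigma$ to the origin. For general $u$, the image of the fibre is an Abel--Jacobi curve through the origin, for a fixed principal polarization. By Torelli's theorem, such curves are parameterized by one or two copies of a curve of genus $g$. So the image does not depend on $u$. Thus the kernel of $H^0(J,\Omega_J)\otimes\cO\to\cN|_R$ is constant, and $\cN|_R\cong\cO$. By \eqref{degN} we have $\deg\gamma_R=1$, and so $\theta\not\equiv0$.

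(2) By Proposition \ref{scalar}, after shrinking $V$ the classifying map $V\to M^{rs}$ is \'etale and carries the VMRT to the tangent directions of Hecke curves. The total space of the VMRT over $V$ therefore has two foliations by curves, coming from $\cK$ and from the Hecke curves. As in \cite{HM01}, we show that they coincide.

Let $\mathcal P$ be the distribution on this total space formed by the vectors which project into the affine tangent space of the VMRT. It is the pullback of the distribution $H^0(R,N^+)$ from either parameter space, so it is preserved by vector fields tangent to either foliation. Choose local generators of the two foliations with the same projection to $TV$. Their difference $v$ is vertical and satisfies $[v,\mathcal P]\subset\mathcal P$. This says that $v$ lies in the kernel of the second fundamental form. But $\II$ contains $\gamma_R(u)\cdot U^*$ by Lemma \ref{sheafW}, and these quadrics have no common kernel. Hence $v=0$, and Proposition \ref{extension} completes the proof.
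\end{proof}

\begin{remark}\label{last}
(1) The twist of $\MG$ is nonzero. Indeed, a general Hecke curve lies over a fixed point of $C$ and the fibration is smooth along it, so the computation of Lemma \ref{alongR} applies. Thus the condition in Theorem \ref{recog}(2) is also necessary for $\cK$ to be the family of Hecke curves on a quotient of $\MG$.

(2) Embed $\cA_E$ in a hyperplane of $\PP^n$ by \eqref{hecketangent} and blow it up. The lines meeting $\cA_E$ give a family of minimal rational curves whose VMRT is $\cA_E$ at every general point, and whose twist is zero. So the twist is not determined by the projective type of the VMRT. This example has Picard number two. Whether a Fano manifold of Picard number one can behave in this way remains open.
\end{remark}

\begin{thebibliography}{99}

\bibitem{B98} A. Beauville, \emph{Fano contact manifolds and nilpotent orbits}, Comment. Math. Helv. \textbf{73} (1998), 566--583.

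\bibitem{BLS98} A. Beauville, Y. Laszlo and C. Sorger, \emph{The Picard group of the moduli of $G$-bundles on a curve}, Compositio Math. \textbf{112} (1998), 183--216.

\bibitem{BMP21} I. Biswas, S. Mukhopadhyay and A. Paul, \emph{Fundamental groups of moduli of principal bundles on curves}, Geom. Dedicata \textbf{214} (2021).

\bibitem{B61} W. M. Boothby, \emph{Homogeneous complex contact manifolds}, Proc. Sympos. Pure Math., vol. III, Amer. Math. Soc., 1961, 144--154.

\bibitem{B70} R. Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math., vol. XVI, Amer. Math. Soc., 1970, 127--131.

\bibitem{CR26} I. Cheltsov and J. Ross, \emph{K-stability of moduli spaces of rank-two bundles over curves}, arXiv:2612.49442.

\bibitem{CCL22} I. Choe, K. Chung and S. Lee, \emph{Minimal rational curves on the moduli spaces of symplectic and orthogonal bundles}, J. Lond. Math. Soc. (2) \textbf{105} (2022), 543--564.

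\bibitem{CHH22} I. Choe, G. H. Hitching and J. Hong, \emph{Simplicity of tangent bundles on the moduli spaces of symplectic and orthogonal bundles over a curve}, arXiv:2211.02439.

\bibitem{F93} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993), 507--568.

\bibitem{HH08} J. Hong and J.-M. Hwang, \emph{Characterization of the rational homogeneous space associated to a long simple root by its variety of minimal rational tangents}, Adv. Stud. Pure Math. \textbf{50} (2008), 217--236.

\bibitem{H00} J.-M. Hwang, \emph{Tangent vectors to Hecke curves on the moduli space of rank 2 bundles over an algebraic curve}, Duke Math. J. \textbf{101} (2000), 179--187.

\bibitem{H01} J.-M. Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes \textbf{6} (2001), 335--393.

\bibitem{H02} J.-M. Hwang, \emph{Hecke curves on the moduli space of vector bundles over an algebraic curve}, Algebraic geometry in East Asia (Kyoto, 2001), World Sci. Publ., 2002, 155--164.

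\bibitem{HL21} J.-M. Hwang and Q. Li, \emph{Characterizing symplectic Grassmannians by varieties of minimal rational tangents}, J. Differential Geom. \textbf{119} (2021), 309--381.

\bibitem{HM01} J.-M. Hwang and N. Mok, \emph{Cartan--Fubini type extension of holomorphic maps for Fano manifolds of Picard number 1}, J. Math. Pures Appl. (9) \textbf{80} (2001), 563--575.

\bibitem{HR04} J.-M. Hwang and S. Ramanan, \emph{Hecke curves and Hitchin discriminant}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{37} (2004), 801--817.

\bibitem{KPSW00} S. Kebekus, T. Peternell, A. J. Sommese and J. A. Wi\'sniewski, \emph{Projective contact manifolds}, Invent. Math. \textbf{142} (2000), 1--15.

\bibitem{K96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{L95} C. LeBrun, \emph{Fano manifolds, contact structures, and quaternionic geometry}, Internat. J. Math. \textbf{6} (1995), 419--437.

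\bibitem{M02} N. Mok, \emph{On Fano manifolds with nef tangent bundles admitting 1-dimensional varieties of minimal rational tangents}, Trans. Amer. Math. Soc. \textbf{354} (2002), 2639--2658.

\bibitem{M08} N. Mok, \emph{Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents}, AMS/IP Stud. Adv. Math. \textbf{42} (2008), 41--61.

\bibitem{NR69} M. S. Narasimhan and S. Ramanan, \emph{Moduli of vector bundles on a compact Riemann surface}, Ann. of Math. (2) \textbf{89} (1969), 14--51.

\bibitem{NR78} M. S. Narasimhan and S. Ramanan, \emph{Geometry of Hecke cycles. I}, C. P. Ramanujam---a tribute, Springer, 1978, 291--345.

\bibitem{OSWW17} G. Occhetta, L. E. Sol\'a Conde, K. Watanabe and J. A. Wi\'sniewski, \emph{Fano manifolds whose elementary contractions are smooth $\PP^1$-fibrations: a geometric characterization of flag varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 573--607.

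\bibitem{ORT} L. Olsson, S. Reppen and T. Tajakka, \emph{Moduli of $\mathcal G$-bundles under nonconnected group schemes and nondensity of essentially finite bundles}, preprint, 2023.

\bibitem{R96} A. Ramanathan, \emph{Moduli for principal bundles over algebraic curves. I, II}, Proc. Indian Acad. Sci. Math. Sci. \textbf{106} (1996), 301--328 and 421--449.

\bibitem{WW26} J. Wang and X. Wen, \emph{Stability of representation cohomology sheaves on moduli spaces of bundles}, arXiv:2610.01481.

\end{thebibliography}

\end{document}
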